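\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tg}{\widetilde{g}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Spaces of Expanding Maps in Dimensions Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article determines the homotopy type of the space of expanding maps of a closed manifold of dimension two or three. We show that homotopic expanding maps are joined by a path of expanding maps, and that each component is homotopy equivalent to the corresponding component of the space of all continuous self-maps. In particular, for $d=2,3$, the expanding maps of $T^d$ homotopic to a given linear one form a space homotopy equivalent to $T^d$. The same holds for volume-preserving maps. In all dimensions, we prove that two expanding maps joined by a path of coverings can be deformed to agree away from finitely many periodic orbits.
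\end{abstract}
\maketitle

{\setcounter{tocdepth}{2}\tableofcontents}

\section{Introduction}
Given a closed Riemannian manifold $M$, a smooth map $f:M\to M$ is called \emph{expanding} if there are constants $c>0$ and $\lambda>1$ so that
\[\|Df^m v\|\geq c\lambda^m\|v\|\quad\text{for all $v\in TM$ and $m\geq 0$.}\]
This condition is open and does not depend on the metric. Expanding maps are completely understood up to topological conjugacy. Shub \cite{Shu} proved that homotopic expanding maps are conjugate, and Gromov \cite{Gro}, building on work of Shub and Franks, proved that each one is conjugate to an affine map of an infranilmanifold.

These conjugacies are usually not differentiable, so they do not say whether one expanding map can be deformed into another without losing expansion on the way. We will answer this question, together with its version for families, for all surfaces and three-manifolds.

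\subsection{Statement of main results}
To our knowledge, it has been an open problem even for the two-torus whether every expanding map can be deformed to a linear one. We first fix some notation.

\begin{definition}
For a closed connected manifold $M$, let $\Exp(M)$ be the space of expanding maps of $M$ with the $C^\infty$-topology, and let $\Map(M)$ be the space of all continuous maps $M\to M$. A \emph{covering} will mean a smooth local diffeomorphism $M\to M$.
\end{definition}

\subsubsection{The space of expanding maps}
Our main theorem says that in low dimensions the only obstructions to deforming expanding maps are those visible among continuous maps.

\begin{theorem}\label{thm:main}
Suppose $M$ is a closed connected manifold of dimension two or three. Then any two homotopic expanding maps of $M$ are joined by a path of expanding maps. Moreover, the inclusion of each path component of $\Exp(M)$ into the component of $\Map(M)$ containing it is a homotopy equivalence.
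\end{theorem}

\begin{corollary}\label{cor:torus}
Let $d=2$ or $3$, and let $A$ be a $d\times d$ integer matrix whose eigenvalues all have modulus greater than one. Then the torus of affine maps $\{x\mapsto Ax+b : b\in T^d\}$ includes as a homotopy equivalence into the space of expanding maps of $T^d$ homotopic to $A$.
\end{corollary}

\begin{proof}
The component of $A$ in $\Map(T^d)$ deformation retracts linearly onto this torus. Now apply Theorem \ref{thm:main}.
\end{proof}

The closest earlier result is the theorem of Farrell--Gogolev \cite{FG} that the Anosov diffeomorphisms of $T^2$ homotopic to a hyperbolic automorphism form a space homotopy equivalent to $T^2$. Gu--Shi \cite{GS} have recently studied the components of the space of three-dimensional Anosov flows. In both settings the expanding direction is one-dimensional. Farrell and Gogolev deform a map by reparametrizing its stable and unstable curves with equilibrium states, and this works because on a curve the Jacobian is the whole derivative. With two or more expanding directions, control of the Jacobian does not prevent some vectors from being contracted.

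\begin{remark}
Some restriction on the dimension is necessary. Another argument from \cite{FG} shows that Corollary \ref{cor:torus} fails for $d\geq 10$; see Section \ref{ssec:high}.
\end{remark}

\subsubsection{Volume-preserving maps}
Boukhecham--Ounesli \cite{BoOu} showed that the Lebesgue-preserving expanding circle maps of degree two form a path-connected space with fundamental group $\Z$, and pointed to infranilmanifolds as the next case to consider. For smooth maps in dimensions two and three, we obtain the following.

\begin{corollary}\label{cor:vol}
Let $\mu$ be a probability measure on $M$ with smooth positive density. Then Theorem \ref{thm:main} remains true with $\Exp(M)$ replaced by the subspace of maps $f$ satisfying $f_\ast\mu=\mu$.
\end{corollary}

\subsubsection{Localization at periodic orbits}
The first half of the proof of Theorem \ref{thm:main} works in every dimension.

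\begin{theorem}\label{thm:loc}
Suppose $f$ and $g$ are expanding maps of a closed connected manifold which are joined by a path of coverings. Then there is a finite union $\Pi$ of periodic orbits of $g$ so that, for every neighbourhood of $\Pi$, the map $f$ is joined by a path of expanding maps to one which agrees with $g$ outside that neighbourhood.
\end{theorem}

The idea is as follows. Let $g_t$ be the path of coverings. Although $g_t$ need not expand, a long composition of the maps $g_t$ does, provided it consists mostly of long runs of $f$ and long runs of $g$. After lifting to a high cover, we may let $t$ depend on the point of $M$. We then choose this dependence so that every orbit rarely meets a transition between $f$ and $g$. This can be arranged everywhere except at short periodic orbits. What remains is a problem about repelling fixed points in $\R^d$, which we solve for $d=2,3$ by studying spheres in a Hopf manifold.

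The use of high covers to shrink a perturbation of an expanding map goes back to Farrell--Jones \cite{FJ}; see also \cite{FG2}. Our choice of transitions is a form of topological Rokhlin tower, and the general position argument behind it is in the spirit of the small boundary property \cite{Lin}.

\subsection*{Outline}
Section \ref{sec:background} collects what we need about expanding maps and about diffeomorphism groups in low dimensions. Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:loc} and \ref{thm:main}. Section \ref{sec:further} proves Corollary \ref{cor:vol} and discusses higher dimensions.

\section{Background on expanding maps and diffeomorphism groups}\label{sec:background}

A \emph{family} of maps or submanifolds is one depending continuously, in the $C^\infty$-topology, on a parameter $z$ in a compact space. When maps of a non-compact manifold are prescribed outside a compact set, this set is required to be independent of $z$. We take homotopies to be smooth in the time variable, as we may by approximation. A space is \emph{weakly contractible} if it is non-empty and every family in it parametrized by a sphere $S^k$, $k\geq 0$, is homotopic to a constant family.

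\subsection{Expanding maps}
A map is expanding exactly when some iterate multiplies the length of every tangent vector by at least two. In particular, the constants $c$ and $\lambda$ can be chosen uniformly over a family. An expanding map $g$ has finitely many periodic points of each period, and it admits an \emph{adapted} metric, for which $\|Dg\,v\|\geq\lambda\|v\|$.

\begin{theorem}[\cite{Shu,Gro}]\label{thm:gromov}
Every expanding map of a closed connected manifold is topologically conjugate to an affine expanding map of an infranilmanifold.
\end{theorem}

In dimensions two and three every homeomorphism is homotopic to a diffeomorphism. So a manifold of these dimensions with an expanding map is a flat surface, a flat three-manifold, or a Nil three-manifold, and the map is homotopic to a smooth conjugate of an affine one.

\subsection{Local models at periodic orbits}\label{ssec:models}
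Fix an expanding map $g$ of $M$, an adapted metric, and a finite union $\Pi$ of periodic orbits. For $p\in\Pi$, let $V_p$ be the universal cover of $M$ based at $p$, with the lifted metric. Set
\[V=\bigsqcup_{p\in\Pi}V_p,\]
write $\pi:V\to M$ for the projection, and identify $\Pi$ with the set of basepoints. The basepoint-preserving lifts $V_p\to V_{g(p)}$ of $g$ form a diffeomorphism $\tg$ of $V$ which expands lengths by at least $\lambda$.

The action of $\Z$ on $V\setminus\Pi$ generated by $\tg$ is free, proper, and cocompact. A partition of unity therefore gives a smooth function $r:V\setminus\Pi\to\R$ with
\[r\circ\tg=r+1.\]
We put $r=-\infty$ on $\Pi$. The sets $\{r\leq a\}$ are compact. They exhaust $V$ as $a\to\infty$ and shrink to $\Pi$ as $a\to-\infty$. Since $dr$ is $\tg$-invariant, there is a constant $C$ so that
\begin{equation}\label{eq:dr}
\|dr\|\leq C\lambda^{-r}\quad\text{on $\{r\geq 0\}$.}
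\end{equation}
By adding a constant to $r$, we can make $\pi$ injective on $\{r\leq a\}$ for any prescribed $a$. We always do this for some $a\geq 2$, and we regard that set as a subset of $M$.

\begin{definition}
A \emph{local model} is a diffeomorphism $G$ of $V$ which agrees with $\tg$ outside a compact set and is expanding for the lifted metric. We write $\cL$ for the space of local models.

Suppose a smooth map $G:V\to V$ agrees with $\tg$ outside $\{r\leq a\}$. For an integer $n>a$, its \emph{implantation} $G^{[n]}:M\to M$ is the map equal to $\pi\circ\tg^{-n}\circ G\circ\tg^{\,n}$ on $\{r\leq 0\}$ and to $g$ elsewhere.
\end{definition}

We will measure implanted maps using the metrics
\[\|v\|_n=\|Dg^nv\|\]
on $M$, whose distance functions we denote $d_n$. Note that $\tg^{\,n}$ maps $(\{r\leq 0\},\|\cdot\|_n)$ into $V$ by a local isometry. Also, any upper or lower bound satisfied by $Dg$ for $\|\cdot\|$ is satisfied for every $\|\cdot\|_n$.

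\begin{lemma}\label{lem:implant}
Given a family $G_z$ in $\cL$, the maps $G_z^{[n]}$ are all expanding once $n$ is sufficiently large.
\end{lemma}

\begin{proof}
Choose $a$ so that $G_z=\tg$ outside $\{r\leq a\}$. Choose $c\leq 1$ and $\nu\in(1,\lambda]$ so that $\|DG_z^mv\|\geq c\nu^m\|v\|$ for all $z$ and $m$, and then fix $m$ with $c\nu^m\geq 2$. Since $G_z$ is a bijection, $G_z^j$ maps $\{r\leq a\}$ onto $\{r\leq a+j\}$.

Let $n>a+m$ and consider an orbit segment of $G_z^{[n]}$ of length $m$. It follows $g$ until it first enters $\{r\leq a-n\}$. From then on it stays in $\{r<0\}$, where $\tg^{\,n}$ conjugates the map isometrically to $G_z$. Hence the $m$th iterate of $G_z^{[n]}$ multiplies $\|\cdot\|_n$ by at least $c\nu^m\geq 2$.
\end{proof}

\subsection{Diffeomorphisms in low dimensions}\label{ssec:diff}
Let $d=2$ or $3$. An \emph{essential sphere} is a smoothly embedded $(d-1)$-sphere in $\R^d\setminus\{0\}$ which encloses the origin. We write $S<S'$ if $S$ and $S'$ are disjoint essential spheres and $S'$ encloses $S$. By the theorems of Schoenflies and Alexander, the closed region between them is then diffeomorphic to $S^{d-1}\times[0,1]$; we call it a \emph{shell}. The following are standard forms of the theorems of Smale and Hatcher (see the appendix to \cite{Hat83}).

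\begin{theorem}[\cite{Sma,Hat83}]\label{thm:smale}
For $d=2,3$, the following spaces are weakly contractible.
\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=0.8cm]
\item The group $\Diff_c(\R^d)$ of compactly supported diffeomorphisms, and its subgroup fixing the origin.
\item The space of essential spheres in a shell, and the space of chains $S_1<\cdots<S_j$ in the interior of a shell.
\end{enumerate}
\end{theorem}

We also need the following statement about closed manifolds.

\begin{theorem}\label{thm:diffM}
Let $M$ be a closed flat surface, or a closed flat or Nil three-manifold, and let $k\geq 0$. If a map $S^k\to\Diff(M)$ is homotopic in $\Map(M)$ to the constant map with value $\id$, then it is also homotopic to this constant map in $\Diff(M)$.
\end{theorem}

For surfaces this is classical when $k=0$ and is due to Earle--Eells \cite{EE} in general. For Haken manifolds it follows from work of Waldhausen, Hatcher, and Ivanov \cite{Wal,Hat76,Iva}, together with \cite{Hat83}. The remaining cases are the non-Haken Nil manifolds, which are covered by Scott and Boileau--Otal \cite{Sco,BoOt} for $k=0$ and by Bamler--Kleiner \cite{BK} for $k\geq 1$.

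\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:loc}}
We prove a more precise version for families, which is what Theorem \ref{thm:main} requires. In this subsection the dimension $d$ of $M$ is arbitrary.

\begin{theorem}\label{thm:locfam}
Let $g$ be an expanding map of $M$, and let $g_{z,t}$, $t\in[0,1]$, be a family of coverings so that $g_{z,0}=g$ and each $f_z=g_{z,1}$ is expanding. Then there are a finite union $\Pi$ of periodic orbits of $g$ and a family of local models $G_z$ so that, for all sufficiently large $n$, the family $f_z$ is homotopic in $\Exp(M)$ to the family $G_z^{[n]}$.
\end{theorem}

Theorem \ref{thm:loc} follows, since the set where $G_z^{[n]}$ differs from $g$ shrinks to $\Pi$ as $n\to\infty$. All constants and cutoff functions below are independent of $z$, so we drop $z$ from the notation.

\subsubsection{Constants}
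Take a metric adapted to $g$. Choose $\lambda>1$, $c\in(0,1)$, and $\Lambda\geq 1$ so that
\[\|Dg\,v\|\geq\lambda\|v\|,\qquad\|Df^mv\|\geq c\lambda^m\|v\|,\qquad\|Dg_tv\|\geq 2c\|v\|,\]
and so that $\|Dg\|\leq\Lambda$ and $\|\partial_tg_t\|\leq\Lambda$. Set $b=8d+22$, and fix an integer $L\geq b$ with
\begin{equation}\label{eq:L}
c^{2b+1}\lambda^{L-b}\geq 2.
\end{equation}
Let $\Pi$ be the set of periodic points of $g$ of period at most $2L$. We use the notation of Section \ref{ssec:models}, normalizing $r$ so that $\pi$ is injective on $\{r\leq 2L+2\}$. Then
\begin{equation}\label{eq:climb}
r(g^ix)=r(x)+i\quad\text{for $x\in\{r\leq 2\}$ and $0\leq i\leq 2L$.}
\end{equation}

\subsubsection{Interpolating between two maps}
For $n\geq 1$, homotopy lifting through the covering $g^n$ gives a unique smooth map $H:M\times[0,1]\to M$ with
\[H(x,0)=g(x)\quad\text{and}\quad g^n(H(x,t))=g_t(g^nx).\]
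For a smooth function $\tau:M\to[0,1]$, define
\[F_\tau(x)=H(x,\tau(x)).\]
The path $H(x,\cdot)$ has speed at most $\Lambda$ for $\|\cdot\|_n$, so
\begin{equation}\label{eq:close}
d_n(F_\tau x,gx)\leq\Lambda.
\end{equation}

\begin{lemma}\label{lem:start}
The map $f$ is joined to $F_1$ by a path of expanding maps, depending continuously on $z$.
\end{lemma}

\begin{proof}
Lift the path of iterates $g_t^n$ through $g^n$ to get maps $\kappa_t$ with $\kappa_0=\id$ and $g^n\kappa_t=g_t^n$. These are coverings homotopic to the identity, hence diffeomorphisms. We have
\[g^n\kappa_tg_t\kappa_t^{-1}=g_t^{n+1}\kappa_t^{-1}=g_tg^n,\]
so $H(\cdot,t)=\kappa_tg_t\kappa_t^{-1}$ by uniqueness of lifts. Thus $\kappa_tf\kappa_t^{-1}$ is the required path.
\end{proof}

Given an orbit $x_j=F_\tau^j(x)$, call a time $j$ \emph{good} if $\tau(x_j)=\tau(x_{j+1})\in\{0,1\}$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:criterion}
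Suppose $\Lambda\|d\tau\|_n\leq c$, and every orbit of $F_\tau$ has at most $b$ bad times in $\{0,\ldots,L-1\}$. Then $\|DF_\tau^Lv\|_n\geq 2\|v\|_n$ for all $v$.
\end{lemma}

\begin{proof}
Differentiating the definition of $F_\tau$ gives
\[Dg^n(DF_\tau v)=Dg_{\tau(x)}(Dg^nv)+d\tau(v)\,\partial_tg_t.\]
So $\|DF_\tau v\|_n\geq c\|v\|_n$ at every point. Where $\tau$ equals zero or one it has an extremum, so the second term vanishes. Along a run of $m$ consecutive good times, $Dg^n$ therefore conjugates $DF_\tau^m$ to $Dg^m$ or to $Df^m$, and lengths grow by at least $c\lambda^m$. There are at most $b+1$ such runs, of total length at least $L-b$. The claim follows from \eqref{eq:L}.
\end{proof}

\subsubsection{A function in general position}
We will sweep $\tau$ across $M$ along the level sets of a function which no orbit segment visits often at the same level.

\begin{lemma}\label{lem:psi}
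There are a smooth function $\psi:M\setminus\Pi\to\R$, extended by $-\infty$ on $\Pi$, and a number $\varepsilon\in(0,\frac12)$ with the following properties.
\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=0.8cm]
\item We have $\psi=r$ on $\{r\leq 2\}$, and $\psi>1$ outside $\{r\leq 1\}$.
\item For all $x\in M$ and $s\in\R$, at most $d+2$ indices $i\in\{0,\ldots,2L\}$ satisfy $|\psi(g^ix)-s|\leq\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\{r\leq 2\}$. The first property defines a non-empty open set in the affine Fr\'echet space of smooth functions agreeing with $r$ on $K$.

Fix times $0\leq i_0<\cdots<i_{d+1}\leq 2L$, and consider the open set of $x$ for which all the points $g^{i_0}x,\ldots,g^{i_{d+1}}x$ lie outside $K$. These points are distinct, since a repeated point would belong to $\Pi$. The values of $\psi$ near them can thus be varied independently. By parametric transversality, for generic $\psi$ the map
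\[x\mapsto\big(\psi(g^{i_0}x),\ldots,\psi(g^{i_{d+1}}x)\big)\in\R^{d+2}\]
is transverse to the diagonal line on this open set. The line has codimension $d+1$, so the map misses it. We fix a $\psi$ which is generic for all choices of times. By \eqref{eq:climb}, the points of a segment $x,gx,\ldots,g^{2L}x$ which lie in $K\setminus\Pi$ have distinct values of $\psi$. Hence $\psi$ takes no real value more than $d+2$ times on such a segment.

Since $\{\psi\geq-1\}$ is compact, the second property now holds for all $s\geq 0$ if $\varepsilon$ is small enough. Suppose $s\leq 0$ and $|\psi(g^ix)-s|\leq\varepsilon$. Then $g^ix\in\{r\leq 1\}$, and by \eqref{eq:climb} and the first property, all later points of the segment have $\psi\geq s+1-\varepsilon>s+\varepsilon$. So in this case there is at most one such index.
\end{proof}

\subsubsection{The cutoff functions}
Fix a smooth function $\beta:\R\to[0,1]$ which is zero on $(-\infty,0]$ and one on $[1,\infty)$. For $s\in\R$ and $\ell\in[1,L]$, define
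\begin{align*}
u_s&=\max\Big\{-1,\ \min\Big\{L+1,\ \frac{2L}{\varepsilon}(s-\psi)\Big\}\Big\},\\
\tau_{s,\ell}(x)&=1-\prod_{k=0}^{L-1}\Big(1-\beta(\ell-k)\,\beta\big(u_s(g^kx)-k\big)\Big).
\end{align*}
Each $\beta(u_s-k)$ is locally constant near the set where $u_s$ is truncated, so $\tau_{s,\ell}$ is smooth. Note that $\tau_{s,L}=1$ for large $s$, and $\tau_{s,1}=\beta(u_s)$.

\begin{lemma}\label{lem:sweep}
There is $R\geq 1$ so that for every $n>R$, the hypotheses of Lemma \ref{lem:criterion} hold for $\tau=\tau_{s,\ell}$ whenever either
\[\text{$\ell=L$ and $s\geq R-n$,}\qquad\text{or}\qquad\text{$1\leq\ell\leq L$ and $s=R-n$.}\]
\end{lemma}

\begin{proof}
In this proof $C$ denotes various constants independent of $R$, $n$, $s$, and $\ell$.

We first estimate derivatives. On $\{\psi\geq 0\}$ we have $\|d\psi\|_n\leq C\lambda^{-n}$. If $R-n-1\leq\psi(x)\leq 0$, then $\psi=r$ near $x$, and $\|d\psi\|_n$ at $x$ equals $\|dr\|$ at $\tg^{\,n}x$. This is at most $C\lambda^{-R}$ by \eqref{eq:dr}. Now $-1<u_s<L+1$ implies $|\psi-s|\leq\varepsilon$, and so $u_s$ is $C\lambda^{-R}$-Lipschitz for $d_n$. Since $g$ is $\Lambda$-Lipschitz for $d_n$, we also get $\|d\tau\|_n\leq C\lambda^{-R}$. This gives the first hypothesis when $R$ is large.

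Consider an orbit $x_j=F_\tau^j(x)$, and set $w_i=u_s(g^ix)$ for $0\leq i\leq 2L$. By \eqref{eq:close}, we have $d_n(g^kx_j,g^{j+k}x)\leq L\Lambda^{2L}$ for $0\leq j\leq L$ and $0\leq k<L$. Enlarging $R$, we may thus assume
\begin{equation}\label{eq:track}
|u_s(g^kx_j)-w_{j+k}|\leq 1.
\end{equation}

In the formula for $\tau(x_j)$, we attribute the term $\beta(\ell-k)\beta(u_s(g^kx_j)-k)$ to the index $i=j+k$. We have $\tau(x_j)=1$ if some term equals one, and $\tau(x_j)=0$ if all terms vanish. By \eqref{eq:track}, the term attributed to $i$ equals
\[\text{one if }k\leq\min\{\ell-1,w_i-2\},\qquad\text{zero if }k\geq\min\{\ell,w_i+1\}.\]
So each index $i$ \emph{forces} $\tau(x_j)=1$ on a possibly empty interval of times ending at $i$, leaves at most three further times \emph{undecided}, and contributes nothing at other times. There are three kinds of indices.
\begin{itemize}[leftmargin=*]
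\item Those with $w_i=-1$ contribute nothing at all.
\item Those with $-1<w_i<L+1$ number at most $d+2$, by Lemma \ref{lem:psi}.
\item Those with $w_i=L+1$ force the times $j$ with $0\leq i-j\leq\ell-1$, and leave undecided only a time with $\ell-1<i-j<\ell$. If $\ell=L$, they leave nothing undecided and each forces $L$ consecutive times. Such an interval cannot lie strictly between $0$ and $L$, so together they force at most two intervals in $\{0,\ldots,L\}$. If instead $s=R-n$, then $s<0$, and these indices are consecutive by \eqref{eq:climb}. Together they force one interval and leave at most one further time undecided.
\end{itemize}
In total, $\tau(x_j)=1$ on a union of at most $d+4$ intervals in $\{0,\ldots,L\}$, and $\tau(x_j)=0$ at all but at most $3d+7$ of the other times. The number of bad times is therefore at most $2(d+4)+2(3d+7)=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:locfam}]
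Let $n>R$. By Lemma \ref{lem:start}, we may start from $F_1$. With $\ell=L$, lower $s$ from a large value to $R-n$, and then lower $\ell$ from $L$ to $1$. By Lemmas \ref{lem:criterion} and \ref{lem:sweep}, this gives a path of expanding maps ending at $F=F_\tau$ with $\tau=\beta(u_{R-n})$.

Lift $g_t$ to a homotopy $\tg_t:V\to V$ starting at $\tg$, and define
\[G(y)=\tg_{\sigma(y)}(y),\qquad\text{where }\sigma=\beta\Big(\frac{2L}{\varepsilon}(R-r)\Big).\]
This map does not depend on $n$, and it agrees with $\tg$ outside $\{r\leq R\}$. On $\{r\leq 0\}$ we have $H(\cdot,t)=\pi\tg^{-n}\tg_t\tg^{\,n}$ and $\tau=\sigma\circ\tg^{\,n}$, while $\tau$ vanishes elsewhere. Hence $F=G^{[n]}$.

It remains to see that $G\in\cL$. Any orbit segment of $G$ of length $L$ is carried by $\tg^{-n}$ into $\{r<0\}$ for large $n$. So Lemma \ref{lem:criterion} gives $\|DG^Lv\|\geq 2\|v\|$ on all of $V$. In particular $G$ is a local diffeomorphism. It is proper and the $V_p$ are simply connected, so it is a diffeomorphism.
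\end{proof}

\subsection{Spheres in Hopf manifolds}
From now on $d=2$ or $3$. In this subsection and the next, $A$ denotes twice an orthogonal transformation of $\R^d$. Let $\cS$ be the space of essential spheres $S$ with $S<AS$. These project to embedded spheres in the Hopf manifold $(\R^d\setminus\{0\})/A$.

\begin{lemma}\label{lem:spheres}
The space $\cS$ is weakly contractible.
\end{lemma}

When the Hopf manifold is $S^1\times S^2$, this is a form of Hatcher's theorem \cite{Hat81}. We also need the non-orientable case, so we give a proof. It uses Hatcher's method of contracting a complex of spheres by innermost disc surgery \cite{Hat95}.

\begin{proof}
Call $T,T'\in\cS$ \emph{adjacent} if they are disjoint and $A^{-1}T<T'<AT$. This relation is symmetric and open. For a finite set $X$ of pairwise adjacent spheres, let $C(X)$ be the space of essential spheres in the shell between its innermost and outermost members; if $X$ has one member, this is a point. Then $C(X)\subset\cS$, and $C(X)$ is weakly contractible by Theorem \ref{thm:smale}.

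A \emph{labelling} of a triangulation of $S^k$ assigns a sphere $T_v\in\cS$ to each vertex, so that neighbouring vertices have adjacent labels. A family $S^k\to\cS$ is \emph{carried} by the labelling if it maps each simplex into $C(X)$, where $X$ is the set of labels of that simplex. By induction over skeleta, a carried family exists and is unique up to homotopy. A \emph{move} replaces one label $T_v$ with a sphere $T'$ adjacent to $T_v$ and to the labels of all neighbours of $v$. Moves do not change the homotopy class, as one sees by repeating the induction with $C(X\cup\{T'\})$ on the simplices containing $v$.

\emph{Every family $S_z$ is homotopic to a carried one.} Take nearby parallel copies
\[S_z<S_z^0<\cdots<S_z^k<AS_z.\]
Take the barycentric subdivision of a fine triangulation of $S^k$, and label the barycentre $v$ of an $i$-simplex by $S_v^i$. If the triangulation is fine enough, this is a labelling, and every carried family $S'_z$ satisfies $S_z<S'_z<AS_z$. The families $S_z$ and $S'_z$ are then sections of the bundle over $S^k$ with weakly contractible fibres $C(\{S_z,S'_z\})$, so they are homotopic in $\cS$.

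\emph{The labels can be moved off the round spheres $\Sigma_j=\{|x|=2^j\}$, $j\in\Z$.} Perturb the labels to be transverse to all the $\Sigma_j$, and suppose some intersection remains. Consider all $(d-1)$-discs $\Delta\subset\Sigma_j$ with boundary on a label $T_v$. Choose one for which $A^{-j}\Delta$ has least volume.

The interior of $\Delta$ misses $T_v$, since otherwise $T_v$ would cut out a smaller disc. Now let $T$ be an $A$-translate of a label, and suppose $T$ is disjoint from $T_v$. Then $T$ also misses $\Delta$. Indeed, if it met $\Delta$, it would do so in closed curves when $d=3$. When $d=2$ it would do so in at least two points, because both ends of $\Delta$ lie on the same side of $T$. Either way we would find a smaller disc.

So the connected set $T_v\cup\Delta$ is disjoint from its own translates and from all translates of the neighbouring labels. Surger $T_v$ along $\Delta$, pushing the result off $T_v$ towards the side containing $\Delta$. We get two spheres, exactly one of which is essential; call it $T'$. Since $T'$ lies close to $T_v\cup\Delta$, it belongs to $\cS$, and replacing $T_v$ by $T'$ is a move. This lowers the number of components of intersection with $\bigcup_j\Sigma_j$, so after finitely many moves none are left.

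\emph{The labels can be moved into a single shell.} Each $T_v$ now lies between $\Sigma_{m(v)}$ and $\Sigma_{m(v)+1}$ for some integer $m(v)$. If these integers are not all equal, take $v$ with $m(v)=m$ maximal. Each neighbour $v'$ of $v$ has $m(v')\in\{m-1,m\}$. Replacing $T_v$ by a round sphere slightly smaller than $\Sigma_m$ is therefore a move. It lowers $m(v)$ without changing the minimum value, so eventually all labels lie between two consecutive spheres $\Sigma_j$. A carried family then lies in a shell disjoint from its translates, and it is null-homotopic in $\cS$ by Theorem \ref{thm:smale}.
\end{proof}

\subsection{Contracting the space of local models}

\begin{proposition}\label{prop:local}
If $M$ has dimension two or three, then $\cL$ is weakly contractible for every choice of $g$ and $\Pi$.
\end{proposition}

Call a diffeomorphism a \emph{source} if it has a fixed point, at which all eigenvalues have modulus greater than one, and every backward orbit converges to this point. Let $\cL(A)$ be the space of sources on $\R^d$ which agree with $A$ outside a compact set. We begin with this special case.

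\begin{lemma}\label{lem:source}
The space $\cL(A)$ is weakly contractible.
\end{lemma}

\begin{proof}
Let $G_z$ be a family in $\cL(A)$ parametrized by a sphere. Conjugating by an isotopy which commutes with $A$ near infinity gives a homotopy in $\cL(A)$. We will use such conjugations to arrange that, for some $\eta>0$,
\begin{equation}\label{eq:radial}
|G_zx|\geq(1+\eta)|x|\quad\text{for all $x$ and $z$.}
\end{equation}

\emph{Step 1: near the fixed point.} The fixed point of $G_z$ depends continuously on $z$. Using the flow of a cut-off constant vector field, we move it to the origin. Let $J_z=DG_z(0)$, and let $P_z$ be the positive definite matrix with
\[|P_zv|^2=\sum_{m\geq 0}|J_z^{-m}v|^2.\]
Then $|P_zJ_zv|>|P_zv|$ for $v\neq 0$. Conjugate by the flow of a cut-off of the linear vector field $\log P_z$. After this, \eqref{eq:radial} holds on a small closed round ball $D$ about the origin.

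\emph{Step 2: near infinity.} The balls $G_z^j(D)$, $j\geq 0$, are strictly nested and exhaust $\R^d$. For $N$ large, $G_z$ agrees with $A$ outside the interior of $G_z^N(D)$ for every $z$, and so $S_z=G_z^N(\partial D)$ is a family in $\cS$. By Lemma \ref{lem:spheres}, it is homotopic in $\cS$ to the constant family $\Sigma_0$. Apply isotopy extension in the Hopf manifold and lift. We obtain isotopies $\Phi_{z,t}$ of $\R^d\setminus\{0\}$ which commute with $A$, start at the identity, and satisfy $\Phi_{z,1}(S_z)=\Sigma_0$.

Cut off the generating vector fields so that they vanish on a ball containing every $G_z(D)$ and are unchanged near infinity. The resulting isotopies of $\R^d$ agree with $\Phi_{z,t}$ near infinity, and we conjugate by them. This does not alter $G_z$ on $D$. For large $m$, the sphere $G_z^{N+m}(\partial D)=A^mS_z$ is carried to $\Sigma_m$. So after increasing $N$, we may assume that $G_z^N(D)$ is a round ball $E$ independent of $z$, and that $G_z=A$ outside its interior.

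\emph{Step 3: in between.} The spheres $G_z^j(\partial D)$ for $0<j<N$ form a family of chains in the interior of $E\setminus D$. By Theorem \ref{thm:smale} and isotopy extension, we may conjugate by isotopies supported there to make every $D_j=G_z^j(D)$ a round ball about the origin.

We claim that now $|G_zx|>|x|$ for all $x\neq 0$. This is clear outside $E$. If $x\in D$, then either $G_zx\in D$ and Step 1 applies, or $G_zx\notin D$. If $x\in D_j\setminus D_{j-1}$ with $1\leq j\leq N$, then $G_zx\notin D_j$. This proves the claim. Since \eqref{eq:radial} already holds near the origin and near infinity, it holds everywhere by compactness, with a smaller $\eta$.

\emph{Step 4: the contraction.} By Theorem \ref{thm:smale}, there is a homotopy $G_{z,t}$ from $G_z$ to $A$ through diffeomorphisms which fix the origin and agree with $A$ outside a ball of some radius $\rho$. These need not be sources, but $|G_{z,t}x|\geq\delta|x|$ for some $\delta\in(0,1)$. Choose a compactly supported radial isotopy $\Theta_t$ with $\Theta_0=\id$ and $|\Theta_tx|\geq|x|$, so that $\Theta_1x=2x/\delta$ for $|x|\leq 2\rho$. Concatenate the three homotopies
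\[\Theta_t\circ G_z,\qquad\Theta_1\circ G_{z,t},\qquad\Theta_{1-t}\circ A.\]
Every map which occurs fixes the origin and satisfies an inequality of the form \eqref{eq:radial}, so it is a source. This joins $G_z$ to the constant family $A$ in $\cL(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
The space $\cL$ is a product over the orbits in $\Pi$, so we may assume $\Pi$ is a single orbit $p_0,\ldots,p_{q-1}$. A local model is then a cycle of diffeomorphisms $G_i:V_{p_i}\to V_{p_{i+1}}$, each agreeing with $\tg$ outside a compact set, whose return map $G_{q-1}\circ\cdots\circ G_0$ is expanding. We can use $G_0,\ldots,G_{q-2}$ and the return map as coordinates. This identifies $\cL$ with the product of the groups $\Diff_c(V_{p_i})$ for $0\leq i\leq q-2$ and the space $\cL'$ of expanding diffeomorphisms of $V_{p_0}$ which agree with $B=\tg^{\,q}$ outside a compact set.

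A diffeomorphism $G$ agreeing with $B$ outside a compact set is expanding if and only if it is a source. Indeed, if it is expanding, then a power of $G^{-1}$ is a contraction of a complete metric space. Conversely, if it is a source, then every orbit segment consists of a stretch near the fixed point, a bounded number of further steps, and a stretch on which $G=B$. The first and last stretches are uniformly expanding.

Finally, we put $B$ in normal form near infinity. Let $D$ be a small metric ball about $p_0$, so that $D$ lies in the interior of $B(D)$. Let $\varphi$ be a chart taking $D$ to the unit ball. Choose $A$ so that $A\varphi B^{-1}$ and $\varphi$ induce the same orientation. By the uniqueness of oriented discs up to isotopy, there is a diffeomorphism from $B(D)$ to the ball of radius two which equals $\varphi$ near $D$ and $A\varphi B^{-1}$ near $\partial B(D)$. Extending outwards equivariantly gives a diffeomorphism $V_{p_0}\to\R^d$ which conjugates $B$ to $A$ outside $D$.

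Hence $\cL'\cong\cL(A)$ and each $V_{p_i}$ is diffeomorphic to $\R^d$. The proposition follows from Lemma \ref{lem:source} and Theorem \ref{thm:smale}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $g\in\Exp(M)$ and $k\geq 0$. Let $f_z$, $z\in S^k$, be a family of expanding maps which is homotopic in $\Map(M)$ to the constant family $g$. We claim that it is also homotopic to $g$ in $\Exp(M)$.

Lift the given homotopy through the covering $g$, starting from the identity. This writes $f_z=g\circ\phi_z$, where the family $\phi_z$ is homotopic in $\Map(M)$ to the identity. Each $\phi_z$ is a covering homotopic to the identity, hence a diffeomorphism. By Theorems \ref{thm:gromov} and \ref{thm:diffM}, there is a homotopy $\phi_{z,t}$ from $\id$ to $\phi_z$ in $\Diff(M)$. Then $g_{z,t}=g\circ\phi_{z,t}$ is a family of coverings to which Theorem \ref{thm:locfam} applies. Let $G_z$ be the resulting family of local models.

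By Proposition \ref{prop:local}, there is a homotopy $G_{z,t}$ in $\cL$ from $G_z$ to $\tg$. Now choose $n$ large enough for both Theorem \ref{thm:locfam} and Lemma \ref{lem:implant}, the latter applied to the whole family $G_{z,t}$. Then $f_z$ is homotopic in $\Exp(M)$ to $G_z^{[n]}$, and $G_{z,t}^{[n]}$ joins this to $\tg^{[n]}=g$. This proves the claim. Consequently, the inclusion $\Exp(M)\to\Map(M)$ is injective on path components and on all homotopy groups.

It remains to check surjectivity on $\pi_k$ for $k\geq 1$. Since $M$ is aspherical, the component of $g$ in $\Map(M)$ is aspherical, and its fundamental group is the centralizer of $g_\ast\pi_1(M)$ in $\pi_1(M)$ \cite{Got}. By Theorem \ref{thm:gromov} and the case $k=0$ above, we may assume that $M$ is an infranilmanifold, covered by a simply connected nilpotent Lie group $\mathcal{N}$, and that $g$ is affine.

Let $\gamma$ lie in the centralizer. It commutes with a lattice in $\mathcal{N}$, so it is a translation by a central element $\exp X$. Conjugation by $g_\ast\pi_1(M)$ fixes $\exp X$, and hence fixes every $\exp(tX)$. Composing a lift of $g$ with the isometries $\exp(tX)$, $t\in[0,1]$, therefore gives maps which descend to $M$. They form a loop of expanding maps representing $\gamma$.

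The inclusion is thus a weak homotopy equivalence on each component. Both spaces are metrizable infinite-dimensional manifolds, so it is a homotopy equivalence \cite{Pal}.\qed

\section{Further results and questions}\label{sec:further}

\subsection{Volume-preserving maps}
Corollary \ref{cor:vol} follows from Theorem \ref{thm:main} and the next observation, which holds in all dimensions.

\begin{proposition}
The space $\Exp(M)$ deformation retracts onto the subspace of maps preserving $\mu$.
\end{proposition}

\begin{proof}
Each $f\in\Exp(M)$ has a unique absolutely continuous invariant probability measure $\mu_f$, and its density is smooth and positive \cite{KS,Sac}. The usual distortion estimates bound each $C^j$-norm of this density locally uniformly in $f$. By uniqueness, it therefore depends continuously on $f$ in the $C^\infty$-topology.

Apply Moser's method \cite{Mos} to the path $(1-t)\mu_f+t\mu$, solving the divergence equation by a gradient for a fixed metric. This gives isotopies $\phi_{f,t}$, continuous in $f$, which start at the identity, satisfy $(\phi_{f,1})_\ast\mu_f=\mu$, and are constant when $\mu_f=\mu$. The deformation retraction is $(f,t)\mapsto\phi_{f,t}\circ f\circ\phi_{f,t}^{-1}$.
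\end{proof}

\subsection{Higher dimensions}\label{ssec:high}
The dimension entered the proof of Theorem \ref{thm:main} in two main places. The first is Theorem \ref{thm:diffM}. For $d\geq 10$, there are diffeomorphisms $\phi$ of $T^d$ which are homotopic but not topologically isotopic to the identity; this is due to Hatcher and Hsiang--Sharpe (see \cite[Prop.~2]{FG}). The argument which Farrell--Gogolev give for Anosov diffeomorphisms then applies without change. Suppose a linear expanding map $A$ were joined to $\phi A\phi^{-1}$ by a path of expanding maps. Structural stability would give a path of conjugacies from the identity to a homeomorphism $h$ so that $h^{-1}\phi$ commutes with $A$. Being homotopic to the identity, $h^{-1}\phi$ would be a translation, and $\phi$ would be topologically isotopic to the identity. So Corollary \ref{cor:torus} fails for $d\geq 10$.

The second is the local Proposition \ref{prop:local}. Its proof breaks down already in dimension four, where Budney--Gabai \cite{BG} found non-separating three-spheres in $S^1\times S^3$ which are not isotopic to the standard one. On the other hand, the local difficulty disappears after iteration.

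\begin{proposition}
In any dimension, if expanding maps $f$ and $g$ are joined by a path of coverings $g_t$, then $f^m$ and $g^m$ are joined by a path of expanding maps for all large $m$.
\end{proposition}

\begin{proof}
With the constants from the proof of Theorem \ref{thm:locfam}, the maps $f^j\circ g_t\circ g^{m-j-1}$ multiply lengths by at least $2c^2\lambda^{m-1}$. For large $m$ they are expanding, and we concatenate these paths for $j=0,\ldots,m-1$.
\end{proof}

We do not know whether passing to an iterate is necessary in dimension four.

\begin{question}
Are there two expanding maps of $T^4$ which are joined by a path of coverings but not by a path of expanding maps?
\end{question}

By Theorem \ref{thm:locfam}, any example can be deformed so that one map is obtained from the other by implanting a local model. The knotted spheres of \cite{BG} are a natural place to look for such a model.

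\begin{thebibliography}{99}

\bibitem{BK} R. Bamler and B. Kleiner, \emph{Diffeomorphism groups of prime 3-manifolds}, J. Reine Angew. Math. \textbf{806} (2024).

\bibitem{BoOt} M. Boileau and J.-P. Otal, \emph{Scindements de Heegaard et groupe des hom\'eotopies des petites vari\'et\'es de Seifert}, Invent. Math. \textbf{106} (1991).

\bibitem{BoOu} H. Boukhecham and H. Ounesli, \emph{Topology of the space of measure-preserving transformations of the circle}, Rend. Istit. Mat. Univ. Trieste \textbf{55} (2023), Art. No. 7.

\bibitem{BG} R. Budney and D. Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem{EE} C. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969).

\bibitem{FG} F. T. Farrell and A. Gogolev, \emph{The space of Anosov diffeomorphisms}, J. London Math. Soc. \textbf{89} (2014); arXiv:1201.3595.

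\bibitem{FG2} F. T. Farrell and A. Gogolev, \emph{Examples of expanding endomorphisms on fake tori}, J. Topol. \textbf{7} (2014); arXiv:1307.3223.

\bibitem{FJ} F. T. Farrell and L. E. Jones, \emph{Examples of expanding endomorphisms on exotic tori}, Invent. Math. \textbf{45} (1978).

\bibitem{Got} D. Gottlieb, \emph{Covering transformations and universal fibrations}, Illinois J. Math. \textbf{13} (1969).

\bibitem{Gro} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981).

\bibitem{GS} R. Gu and Y. Shi, \emph{The Teichm\"uller space of a 3-dimensional Anosov flow}, arXiv:2602.04249.

\bibitem{Hat76} A. Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds}, Topology \textbf{15} (1976).

\bibitem{Hat81} A. Hatcher, \emph{On the diffeomorphism group of $S^1\times S^2$}, Proc. Amer. Math. Soc. \textbf{83} (1981).

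\bibitem{Hat83} A. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. \textbf{117} (1983).

\bibitem{Hat95} A. Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem{Iva} N. Ivanov, \emph{Groups of diffeomorphisms of Waldhausen manifolds}, Zap. Nauchn. Sem. LOMI \textbf{66} (1976).

\bibitem{KS} K. Krzy\.zewski and W. Szlenk, \emph{On invariant measures for expanding differentiable mappings}, Studia Math. \textbf{33} (1969).

\bibitem{Lin} E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES \textbf{89} (1999).

\bibitem{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

\bibitem{Pal} R. Palais, \emph{Homotopy theory of infinite dimensional manifolds}, Topology \textbf{5} (1966).

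\bibitem{Sac} R. Sacksteder, \emph{The measures invariant under an expanding map}, in G\'eom\'etrie diff\'erentielle, Lecture Notes in Math. \textbf{392}, Springer, 1974.

\bibitem{Sco} P. Scott, \emph{Homotopy implies isotopy for some Seifert fibre spaces}, Topology \textbf{24} (1985).

\bibitem{Shu} M. Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. \textbf{91} (1969).

\bibitem{Sma} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\bibitem{Wal} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968).

\end{thebibliography}
\end{document}
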